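\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\W}{\mathcal W}
\newcommand{\ba}{\mathbf a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
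\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[A centralizer dichotomy]{A centralizer dichotomy near affine maps of higher rank simple homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact quotient of a simple Lie group of real rank at least two, and let $f_0$ be any partially hyperbolic affine map of $X$. We prove that a smooth diffeomorphism $C^1$-close to $f_0$ either is smoothly conjugate to an affine map, or has a centralizer that is relatively compact modulo its own iterates. No invariant volume and no structure on the centralizer are assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For $f\in\Diff^\infty(X)$, let
\[
\cZ(f)=\{g\in\Diff^\infty(X):gf=fg\},
\]
and let $\overline{\cZ}(f)$ be its closure in $\mathrm{Homeo}(X)$. An affine map of a homogeneous space usually commutes with many other maps, while a typical perturbation is expected to commute only with its powers. Local centralizer rigidity asks what can happen between these extremes. We answer this for compact quotients of simple Lie groups of higher rank.

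Throughout, $G$ is a connected simple Lie group with finite center and real rank at least two, $\Gamma<G$ is a cocompact lattice, and $X=G/\Gamma$. An \emph{affine map} is a left translation composed with an automorphism of $G$ that preserves $\Gamma$. Every affine map $f_0$ has a power that is a translation $x\mapsto ax$. Let $e^{\ba}$ be the hyperbolic Jordan component of $a$. Then $f_0$ is partially hyperbolic exactly when $\ba\ne0$, and these maps are the affine $K$-systems on $X$. We write $L=Z_G(\ba)^0$, and $K_L$ for a maximal compact subgroup of $L$.

\begin{thm}\label{main}
Let $f_0$ be a partially hyperbolic affine map of $X$. Every $f\in\Diff^\infty(X)$ sufficiently $C^1$-close to $f_0$ satisfies at least one of the following.
\begin{enumerate}
\item $\overline{\cZ}(f)$ is a Lie group and $\overline{\cZ}(f)/\langle f\rangle$ is compact.
\item $f$ is $C^\infty$ conjugate to an affine map.
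\end{enumerate}
If $f_0$ is the translation by $a\in L$, then the map in \textup{(2)} is the translation by some $a'\in L$ close to $a$.
\end{thm}

The group $\cZ(f)$ is itself known to be a Lie group \cite{Wang,DWWX}. The theorem determines the dimension at which rigidity begins.

\begin{cor}\label{dim}
In the setting of Theorem \ref{main}, if $\dim\cZ(f)>1+\dim K_L$, then $f$ is $C^\infty$ conjugate to an affine map. For the translation $f_0$ by $e^{\ba}$ the bound is sharp: there are $f$ arbitrarily $C^\infty$-close to $f_0$, with $\dim\cZ(f)=1+\dim K_L$, that are not $C^1$ conjugate to an affine map.
\end{cor}

\begin{cor}\label{sln}
Let $G=\SL_n\R$ with $n\ge3$, and let $f_0$ be the translation by a positive diagonal matrix other than the identity. If $f\in\Diff^\infty(X)$ is sufficiently $C^1$-close to $f_0$ and $\dim\cZ(f)\ge\dim\cZ(f_0)$, then $f$ is $C^\infty$ conjugate to the translation by a positive diagonal matrix.
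\end{cor}

\begin{rmk}
In case \textup{(1)}, $\overline{\cZ}(f)$ is a compact extension of $\Z$ or $\R$. So Theorem \ref{main} proves Conjecture 2 of \cite{DWWX}, that a perturbation whose centralizer has no rank one factor is smoothly affine, for all affine $K$-systems on $X$. It applies to discrete centralizers, and to centralizers whose extra elements resemble unipotent translations.
\end{rmk}

\subsection{Earlier work}

The question of how large a centralizer can be goes back to Smale \cite{Smale}. Centralizer rigidity for partially hyperbolic maps was introduced by Damjanovi\'c, Wilkinson and Xu \cite{DWX}. The conjectures for affine $K$-systems are due to Damjanovi\'c, Wilkinson, Wu and Xu \cite{DWWX}, who modeled them on a dichotomy for toral automorphisms that follows from \cite{RHW}.

The closest results are the following three. Wang \cite{Wang} proved rigidity near generic elements of the Weyl chamber flow of a split simple group, assuming $\dim\cZ(f)\ge2$. In \cite{Wang26} she treated non-generic elements for which $\cZ(f_0)$ has center of dimension at least two, assuming that $\cZ(f)$ is virtually isomorphic to $\cZ(f_0)$. She also asked there about non-diagonalizable translations and about the critical dimension, and gave the type of example that shows Corollary \ref{dim} is sharp. Wang and Wilkinson \cite{WW} treated all non-trivial diagonal maps for $\SL_n\R$, $n\ge5$. Besides the virtual isomorphism, they assume that $f$ preserves volume, lies in a $C^2$-bounded set, and has a ``$K$-regular'' centralizer action.

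Corollary \ref{sln} removes these three hypotheses, weakens the isomorphism to a dimension count, and includes the two low rank maps left open in \cite{WW}. Theorem \ref{main} answers Questions 1--4 of \cite{WW}, and their Question 5 for simple groups. The results of \cite{Wang,Wang26} for non-simple and twisted groups are not covered here.

Several of our tools come from the rigidity theory of higher rank actions. Holonomy along $su$-cycles was introduced by Katok and Kononenko \cite{KK}. Damjanovi\'c and Katok \cite{DK}, Vinhage \cite{Vin}, and Vinhage and Wang \cite{VW} killed such cycles by contraction and central extensions; Section \ref{sec:group} adapts their scheme, whose algebra goes back to Steinberg. The comparison of centralizer elements with translations, and the results of Section \ref{sec:lift}, follow \cite{Wang,Wang26}. Contracting along a divergent sequence, instead of a single map, recalls Zeghib's approximately stable directions \cite{Zeg}. The use of normal forms for smoothness is due to Katok and Spatzier \cite{KS97}.

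\subsection{Outline of the proof}

The earlier proofs find a second partially hyperbolic element in $\cZ(f)$. Under our hypothesis there may be none. We show instead that the stable and unstable holonomies of $f$ generate an action of the universal cover $\widetilde G$.

In Section \ref{sec:prelim} we encode these holonomies as an action of the free product $U^+*U^-$ of the horospherical subgroups. If (1) fails, there is a sequence $g_n\in\cZ(f)$ diverging transversally to $\langle f\rangle$. Section \ref{sec:cent} shows that $g_n$ barely distorts the directions in which $su$-cycles fail to close. In Section \ref{sec:rel} this forces every cycle contracted by $g_n$ to close. A nonlinear version of Mautner's argument supplies the cycles that $g_n$ misses, and we obtain the $\widetilde G$-action. Section \ref{sec:top} turns it into a conjugacy, Section \ref{sec:smooth} proves that the conjugacy is smooth, and Section \ref{sec:end} finishes the proofs.

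\subsection{Further questions}

We do not treat irreducible lattices in non-simple groups, twisted products, or non-compact quotients. For a product, $g_n$ may diverge much faster in one factor than in another, and our error terms would then hide the slower factor. Does Conjecture 2 of \cite{DWWX} hold in these cases?

\section{Setting and preliminaries}\label{sec:prelim}

\subsection{Notation and constants}

Until Section \ref{sec:end} we assume that $f_0x=ax$ with $a\in L$. Choose a Cartan decomposition with a maximal split abelian subspace $\fa\ni\ba$, and denote the root spaces by $\fg_\lambda$. For $\xi\in\fa$ put
\[
N_\xi=\exp\bigoplus_{\lambda(\xi)<0}\fg_\lambda,\qquad U^-=N_{\ba},\qquad U^+=N_{-\ba}.
\]
Let $|g|$ be the distance by which $g$ moves the base point of the symmetric space. This function is proper, subadditive and comparable to $\log\|\Ad g\|$, and $|e^\xi|=\|\xi\|$. Every element of $L$ has the form $ke^\xi k'$ with $k,k'\in K_L$ and $\xi\in\fa$. Metrics on groups are right-invariant.

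We use a small parameter $\epsilon>0$, and take $f$ as $C^1$-close to $f_0$ as $\epsilon$ requires. A \emph{constant}, written $C$, $\delta$ or $\theta$, is a positive number independent of $f$ and $\epsilon$. Bounds written $O(\cdot)$ may depend on $f$. Only finitely many constants occur, and $\epsilon$ is small in terms of them. The integer $r\ge2$ is a constant, chosen in Section \ref{sec:smooth}.

We use two general facts about transformation groups.

\begin{thm}[\cite{RSS}; see also \cite{Wil}]\label{rss}
A locally compact subset of a manifold is a $C^1$ submanifold if any of its points can be carried to any other by an ambient $C^1$ diffeomorphism preserving the subset.
\end{thm}

\begin{thm}[{\cite[Chapter V]{MZ}}]\label{mz}
A locally compact group acting continuously and faithfully on a connected manifold by $C^1$ diffeomorphisms is a Lie group. A continuous action of a Lie group by $C^r$ diffeomorphisms is jointly $C^r$.
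\end{thm}

\subsection{Leaf conjugacy and local holonomy}

The following facts are standard \cite{HPS,PSW,PSW12,Sag}; they are collected in \cite[Section 2]{WW}.

There is a leaf conjugacy $\phi$ from the foliation by $L$-orbits to the center foliation of $f$. It is $C^0$-close to the identity, bi-H\"older with a constant exponent, and uniformly a $C^r$ diffeomorphism along leaves. \emph{Until Section \ref{sec:smooth} we transport $f$, its foliations and its centralizer by $\phi$.} Then $f(x)=\alpha(x)x$, where $\alpha:X\to L$ is H\"older and uniformly close to $a$. Write $f^k(x)=\alpha_k(x)x$. As $e^{\ba}$ is central in $L$ and $|a^ke^{-k\ba}|=o(|k|)$, we have
\begin{equation}\label{alpha}
|\alpha_k(x)e^{-k\ba}|\le\epsilon|k|+O(1),\qquad \|Df^k|_{Lx}\|=O(e^{\epsilon|k|}).
\end{equation}

For $u$ in a fixed small ball of $U^-$, there is a unique small $p(x,u)\in L$ with $p(x,u)ux\in\W^s_{loc}(x)$. The function $p$ is uniformly close to $1$. It is H\"older with a constant exponent, because $\phi$ and the stable foliation are. The local stable holonomies between center leaves are uniformly $C^r$, and their derivatives vary continuously. The same holds for $U^+$ and $\W^u$.

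\subsection{The holonomy action}

Let $Y=X\times L$. For $y=(x,\pi)$ write $x(y)=x$, $\pi(y)=\pi$ and $z(y)=\pi^{-1}x$. Thus $x$ is a point of the perturbed system, and $z$ is a point of the model on the same center leaf. A \emph{fiber} is a level set of $z$; we identify it with $L$ through $\pi$. A \emph{center leaf of $Y$} is a set $Lx\times L$, with its leafwise metric. Fix $y_0=(x_0,1)$. Let $f$ and $\ell\in L$ act on $Y$ by
\[
f(x,\pi)=(fx,\alpha(x)\pi),\qquad \ell(x,\pi)=(x,\pi\ell^{-1}).
\]
These actions commute, $f$ preserves each fiber, and $L$ maps fibers isometrically to fibers.

Let $u\in U^-$. If $u'=\pi u\pi^{-1}$ is small, put $u(x,\pi)=(pu'x,p\pi)$ with $p=p(x,u')$. In general put $uy=f^{-k}uf^ky$ with $k$ large. Then $uy$ is the unique point $y'$ such that
\begin{equation}\label{char}
z(y')=uz(y),\quad x(y')\in\W^s(x(y)),\quad \lim_{k\to\infty}\pi(f^ky')\pi(f^ky)^{-1}=1.
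\end{equation}
So we have an action of $U^-$ that commutes with $f$ and is normalized by $L$. Define the action of $U^+$ in the same way. We obtain an action of $L\ltimes\cF$ on $Y$, where $\cF=U^+*U^-$. Elements of $\cF$ are \emph{words}, with \emph{letters} in $U^\pm$. The image $\bar w\in G$ of $w\in L\ltimes\cF$ is its \emph{value}, and $z(wy)=\bar wz(y)$.

For $f=f_0$, a word acts by $w(x,\pi)=(\pi\bar w\pi^{-1}x,\pi)$. As $f\to f_0$, the action converges to this one, uniformly on compact sets of letters and points.

Put $\tau_s=e^{s\ba}f^{\lfloor s\rfloor}$. Conjugating an element of $L\ltimes\cF$ by $\tau_s$ or by $e^{s\ba}$ gives the same map of $Y$.

\begin{lem}\label{est}
On the set where $u\in U^\pm$, $|u|\le S$ and $|\pi(y)|\le S$, the following hold.
\begin{enumerate}
\item[(a)] $|\pi(uy)\pi(y)^{-1}|\le C\epsilon S+O(1)$.
\item[(b)] $u$ maps fibers to fibers by $C^r$ diffeomorphisms, and the derivative and its inverse are $O(e^{C\epsilon S})$.
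\item[(c)] At scales below $e^{-CS}$, the map $(u,y)\mapsto uy$ is $\theta$-H\"older, with H\"older constant $O(e^{CS})$.
\end{enumerate}
Moreover, $\tau_s^{\pm1}$ changes $|\pi|$ by at most $\epsilon|s|+O(1)$, and is $O(e^{C\epsilon|s|})$-Lipschitz along center leaves of $Y$.
\end{lem}

\begin{proof}
Take $u\in U^-$ and write $u=f^{-k}uf^k$, with $k\le CS+O(1)$ so large that the local formula applies at $f^ky$. Then $\pi(uy)\pi(y)^{-1}=\alpha_k(x(uy))^{-1}p\,\alpha_k(x(y))$ with $p$ small. So (a) and (b) follow from \eqref{alpha}. Before transport by $\phi$, the maps $f^{\pm k}$ are $e^{Ck}$-Lipschitz. Hence $f^{\pm k}$ and $\alpha_{\pm k}$ are H\"older with a constant exponent and H\"older constant $O(e^{Ck})$, which gives (c). The last assertion follows from \eqref{alpha} and the identity $\alpha_k(\ell x)=\ell_k\alpha_k(x)\ell^{-1}$, where $f^k(\ell x)=\ell_kf^kx$.
\end{proof}

\subsection{Words with values in $L$}

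The sum of $\fu^+$, $\fu^-$ and the spaces $[\fg_\lambda,\fg_\mu]$ with $\lambda(\ba)=-\mu(\ba)>0$ is an ideal of $\fg$. So $\fl$ has a basis $[E_i,E_i']$, $1\le i\le l$, with $E_i\in\fg_{\lambda_i}$, $E_i'\in\fg_{\mu_i}$ and $\lambda_i(\ba)=-\mu_i(\ba)>0$. Put $\nu_i=\lambda_i+\mu_i$. Write $e^{tE_i}e^{E_i'}=u^-\ell u^+$ in $U^-LU^+$, and define the word
\[
q_i(t)=(u^-)^{-1}\,e^{tE_i}\,e^{E_i'}\,(u^+)^{-1}.
\]
Then $q_i(0)=1$ in $\cF$. The value $\bar q_i(t)$ lies in $L$ and has derivative $[E_i,E_i']$ at $t=0$. If $\nu_i=0$, we use $q_i(t)$ only for small $t$. If $\nu_i\neq0$, then $E_i$ and $E_i'$ generate a nilpotent Lie algebra. In that case $q_i(t)$ is defined for all $t$, its letters are polynomial in $t$, and its value lies in $\exp(\fg_{\nu_i}+\fg_{2\nu_i})$. For $\xi\in\fa$ and $s=\mu_i(\xi)/\mu_i(\ba)$ we have
\begin{equation}\label{scale}
e^\xi q_i(t)e^{-\xi}=\tau_s\,q_i(e^{\nu_i(\xi)}t)\,\tau_s^{-1}.
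\end{equation}

On a ball about $0$ in $\fl$, of constant radius, there are unique small analytic functions $t_i(\zeta)$ for which
\[
Q(\zeta)=q_1(t_1(\zeta))\cdots q_l(t_l(\zeta))\quad\text{has value }e^\zeta .
\]
A continuous map uniformly close to a local homeomorphism covers a ball, by degree theory. Comparison with $f_0$ therefore gives two facts.
\begin{itemize}
\item[(A1)] If $\pi(y)\in K_L$, the image of $\zeta\mapsto e^{-\zeta}Q(\zeta)y$ contains a ball of constant radius about $y$ in its fiber.
\item[(A2)] There is a compact set $\cP$ of words, with a constant bound on the number of letters, such that $Y=L\cP y_0$.
\end{itemize}
For (A2), note that when $\pi(y)=1$ the points $x(u^-Q(\zeta)u^+y)$ cover a ball of constant radius about $x(y)$, and concatenate a bounded number of such steps.

Let $\xi\in\fa$. A \emph{$\xi$-generator} is an element of $U^\pm\cap N_\xi$, or a word $q_i(t)^{\pm1}$ with $\nu_i(\xi)<0$. The product of the $\bar q_i(t_i)$ with $\nu_i(\xi)<0$ parametrizes $N_\xi\cap L$ near $1$. It is equivariant under the contraction by $e^{\xi}$, so it is a global parametrization, with polynomial bounds in both directions. Hence every element of $N_\xi$ is the value of a product of at most $l+2$ generators. A \emph{$\xi$-relation} is a product of at most $3l+6$ $\xi$-generators that has trivial value.

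\subsection{Negligible families}

Let $R\to\infty$ be a parameter. A family of words $w_R$ is \emph{moderate} if $w_R$ has at most $C$ letters, each with $|u|\le CR$. A family $c_R\in L\ltimes\cF$ is \emph{negligible} if there is a constant $\delta$ such that, for large $R$,
\[
d(c_R^{\pm1}y,y)\le e^{-\delta R}\quad\text{whenever }|\pi(y)|\le\delta R .
\]
For families of words we also say \emph{negligible on $Y'$}, where $Y'\subset Y$ is $\cF$-invariant, if this holds for $y\in Y'$. A product of boundedly many negligible families is negligible.

\begin{lem}\label{negl}
\begin{enumerate}
\item A negligible family with trivial value stays negligible after conjugation by moderate words, or by $e^{s\ba}$ with $|s|\le CR$. The assertion about moderate words also holds on $Y'$.
\item Elements of $U^\pm$ or $L$ within $e^{-\delta R}$ of $1$ are negligible. So are the words $e^{s\ba}q_i(t)e^{-s\ba}$ with $|t|\le e^{-\delta R}$ and $|s|\le CR$.
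\item If $c$ is a $\xi$-relation and $\xi-v\in\R\ba$, then $e^{Rv}ce^{-Rv}$ is negligible, with a constant depending on $\xi$ and $v$ but not on $c$.
\end{enumerate}
\end{lem}

\begin{proof}
An element with trivial value moves points within their fibers. By Lemma \ref{est}, moderate words and the maps $\tau_s$ change $|\pi|$ by at most $C\epsilon R$, and distort fibers by at most $e^{C\epsilon R}$. This gives (1).

The first part of (2) follows from Lemma \ref{est}(c). So does the negligibility of $q_i(t)$, by comparison with $q_i(0)=1$. Now apply (1) to $\bar q_i(t)^{-1}q_i(t)$, and use that $e^{s\ba}$ commutes with $\bar q_i(t)$.

By (2) and \eqref{scale}, $e^{R\xi}ce^{-R\xi}$ is negligible. It has trivial value, so (3) follows from (1).
\end{proof}

\section{The centralizer along the center foliation}\label{sec:cent}

\subsection{Lifting the centralizer to $Y$}\label{sec:lift}

Let $\cC$ be the group of homeomorphisms of $Y$ that preserve each fiber and commute with $L\ltimes\cF$. Give it the compact-open topology.

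\begin{lem}\label{proper}
The group $\cC$ is a Lie group, and it acts freely and properly on each fiber.
\end{lem}

\begin{proof}
By (A2) and the identity $c(\ell wy_0)=\ell w(cy_0)$, an element $c$ is determined by $cy_0$. If $c_jy_0$ converges, the same identity shows that $c_j$ converges uniformly on compact sets. Writing $c_jy_0=\ell_jw_jy_0$ with $w_j\in\cP$ shows that $c_j^{-1}y_0$ is bounded, so the limit is invertible. Thus the action is free and proper.

The stabilizer of a fiber in $L\ltimes\cF$ acts transitively on it by $C^1$ diffeomorphisms commuting with $c$. By Theorem \ref{rss}, the graph of $c$ on the fiber is a $C^1$ submanifold. Its projection to the first factor has a regular point by Sard's theorem, and so is regular everywhere by homogeneity. Hence $c$ is $C^1$ on the fiber, and Theorem \ref{mz} applies.
\end{proof}

Let $H$ be the group of maps $g(x,\pi)=(gx,\beta(g,x)\pi)$ of $Y$ that commute with $f$, where $g\in\cZ(f)$, the map $\beta(g,\cdot):X\to L$ is continuous, and $gx=\beta(g,x)x$. By \eqref{char}, $H\subset\cC$.

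\begin{lem}\label{index}
The map $H\to\cZ(f)$ has finite kernel, and its image has finite index.
\end{lem}

\begin{proof}
The kernel lies in the center of $\Gamma$. The group $\pi_1(X)$ is a lattice in $\widetilde G$, so it has property (T) \cite{BHV} and finite abelianization. With Mostow rigidity this shows that $\mathrm{Out}(\pi_1X)$ is finite. So a finite index subgroup of $\cZ(f)$ has lifts $\tilde g$ to $G$ that commute with $\Gamma$. The commutator of $\tilde g$ with the lift $x\mapsto\alpha(x)x$ of $f$ lies in the finite center of $\Gamma$. After passing to finite index again, it is trivial.

Then $\beta(x)=\tilde g(x)x^{-1}$ is a continuous function on $X$, and $\beta(f^kx)=\alpha_k(gx)\beta(x)\alpha_k(x)^{-1}$ is bounded for $k\in\Z$. By \eqref{alpha}, $\Ad\beta(x)$ must preserve each eigenspace of $\operatorname{ad}\ba$. So $\beta(x)\in Z_G(\ba)$, and $L$ has finite index in this group.
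\end{proof}

\subsection{A divergent sequence}

Suppose that $\overline H/\langle f\rangle$ is not compact. By Lemma \ref{proper} there are $g_n\in H$, each minimizing $|\beta(\cdot,x_0)|$ in its coset modulo $\langle f\rangle$, such that
\begin{equation}\label{seq}
\beta(g_n,x_0)=k_ne^{v_n}k_n',\qquad R_n:=\|v_n\|\to\infty ,
\end{equation}
with $k_n,k_n'\in K_L$ and $v_n\in\fa$. Pass to a subsequence along which $k_n'\to k'$ and $v_n/R_n\to v_f$. Minimality and \eqref{alpha} give
\begin{equation}\label{orth}
\|v_f+s\ba\|\ge1-\epsilon|s|\qquad\text{for all }s\in\R .
\end{equation}
Sections \ref{sec:cent}--\ref{sec:smooth} prove the following statement. In them, constants may depend on $v$.

\begin{prop}\label{key}
Let $v\in\fa$ be a unit vector orthogonal to $\ba$, and let $\epsilon$ be small enough in terms of $v$. If $\overline H/\langle f\rangle$ is not compact and $\|v_f-v\|<\epsilon$, then $f$ is $C^\infty$ conjugate to the translation by some $a'\in L$ close to $a$.
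\end{prop}

We abbreviate $R=R_n$, and take $n$ large. If $x=x(wy_0)$ with $w\in\cP$, then $\beta(g_n,x)\pi(wy_0)=\pi(wg_ny_0)$. So Lemma \ref{est}(a) gives
\begin{equation}\label{almost}
\beta(g_n,x)=p\,\beta(g_n,x_0)\,p',\qquad |p|\le C\epsilon R,\quad |p'|=O(1).
\end{equation}
In particular $|\beta(g_n^{\pm1},x)|\le2R$. Put $\Lambda=e^{C_1\epsilon R}$. Here $C_1\ge1$ is a constant such that words in $\cP$ distort fibers by at most $\Lambda^{1/2}$ at points with $|\pi|\le2R$. For the rest of this section, $g$ denotes $g_n$ or $g_n^{-1}$.

\subsection{The holonomy group}

For $y\in Y$ define
\[
\Hol(y)=\{\ell\in L:\ell y\in\cF y\}.
\]
This is a subgroup of $L$. It does not change when $y$ is moved by $\cF$ or by $H$, and it is conjugated when $y$ is moved by $L$. Let $\mathcal M(y)\subset\mathrm{End}(\fg)$ be the linear span of $\Ad\Hol(y)$, which is an algebra. Put
\[
M(y)=\{\ell\in L:\Ad\ell\in\mathcal M(y)\},\qquad
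\mathfrak m(y)=\{\zeta\in\fl:\operatorname{ad}\zeta\in\mathcal M(y)\}.
\]
Then $M(y)$ is a closed subgroup. For $\zeta$ in a ball of constant radius, $e^\zeta\in M(y)$ if and only if $\zeta\in\mathfrak m(y)$.

\begin{lem}\label{linear}
Conjugation by $\Ad\beta(g,x_0)$, restricted to $\mathcal M(y_0)$, has norm at most $\Lambda^C$.
\end{lem}

\begin{proof}
Given a word $w$ with $wy_0\in Ly_0$, join each of its intermediate points back to $Ly_0$ using (A2). This shows that $\Hol(y_0)$ is generated by elements $\ell$ with $\ell y_0=wy_0$, where $w$ has at most $C$ letters. The algebra $\mathcal M(y_0)$ is spanned by products of at most $(\dim G)^2$ generators. So it has a basis $\Ad\ell_i$ with $\ell_iy_0=w_iy_0$, where each $w_i$ has at most $C$ letters.

Put $\beta=\beta(g,x_0)$. Since $g$ commutes with $L\ltimes\cF$, we have $\beta\ell_i^{-1}=\pi(\ell_igy_0)=\pi(w_igy_0)$. Lemma \ref{est}(a) now gives $|\beta\ell_i^{-1}\beta^{-1}|\le C\epsilon R$.
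\end{proof}

\subsection{Slow growth along holonomy orbits}

The map $g$ may expand a center leaf at a rate comparable to $e^R$. The next proposition shows that it does not do so in directions produced by $su$-cycles.

\begin{prop}\label{neutral}
There is $\rho>0$, depending on $f$, such that the following holds for large $n$. If $y$ and $y'\in\cF y$ lie in one fiber and $d(y,y')<\rho$, then $d(gy,gy')\le\Lambda^Cd(y,y')$.
\end{prop}

\begin{proof}
\step{Step 1. An invariant family of submanifolds.}
The sets $M(y)\cF y$ partition $Y$. By (A2), $M(y_0)\cF y_0=M(y_0)\cP y_0$, which is closed. Let $F(y)$ be the intersection of $M(y)\cF y$ with the fiber through $y$. The stabilizer of this fiber in $M(y)\ltimes\cF$ acts transitively on $F(y)$. So $F(y)$ is a closed $C^1$ submanifold, by Theorem \ref{rss}.

The groups $L\ltimes\cF$ and $H$ permute the manifolds $F(y)$. Each pair $(F(y),y)$ is the image of $(F(y_0),y_0)$ under an element of $L\cP$. So these manifolds have uniform $C^1$ charts, and their intrinsic and ambient distances are uniformly comparable at small scales. It is therefore enough to prove $\|Dg|_{TF}\|\le\Lambda^C$.

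\step{Step 2. A covering by few connected sets.}
We claim that there is a constant $C_2$ with the following property. For each $m\ge1$ and large $n$, a fixed neighborhood of $y_0$ in $F(y_0)$ is covered by at most $\Lambda^{C_2m}$ connected sets $S\subset F(y_0)$ with
\begin{equation}\label{small}
\operatorname{diam}S\le\Lambda^{-m-3},\qquad \operatorname{diam}gS\le\Lambda^{-m-3}.
\end{equation}

Write $\beta(g,x_0)=kbk''$ with $b=e^\xi$ and $k,k''\in K_L$. We may work at $y=k''y_0$, since $L$ acts isometrically on fibers. Then $\pi(bgy)=k$. By Lemma \ref{linear}, $\Ad b$ has norm at most $\Lambda^C$ on $\mathfrak m(y)$. The point $\mathrm{ev}(\zeta)=e^{-\zeta}Q(\zeta)y$ lies in $F(y)$ exactly when $\zeta\in\mathfrak m(y)$. So by (A1), $\mathrm{ev}$ maps a ball of $\mathfrak m(y)$ onto a set containing a fixed neighborhood of $y$ in $F(y)$. The map $\mathrm{ev}$ is H\"older. We show that $g\circ\mathrm{ev}$ is H\"older on this ball, with a constant exponent and H\"older constant $\Lambda^C$. The claim then follows by cutting the ball into cubes of side $\Lambda^{-Cm}$.

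Use coordinates on $\fl$ that are weight vectors for $\fa$. By \eqref{scale}, every monomial in the Taylor series of $t_i(\zeta)$ has weight $\nu_i$. By Dickson's lemma, each of these monomials is divisible by one of finitely many of them. So $t_i=\sum_jP_{ij}A_{ij}$, where the $P_{ij}$ are monomials of weight $\nu_i$ and the $A_{ij}$ are analytic. Hence
\[
t_i'(\zeta):=e^{\nu_i(\xi)}t_i(\zeta)=\sum_jP_{ij}(\Ad(b)\zeta)\,A_{ij}(\zeta)
\]
is bounded by $\Lambda^C$ and is $\Lambda^C$-Lipschitz on the ball of $\mathfrak m(y)$.

By \eqref{scale}, the point $g\,\mathrm{ev}(\zeta)$ has the same $X$-coordinate as
\[
\Big(\prod_i\tau_{s_i}\,q_i(t_i'(\zeta))\,\tau_{s_i}^{-1}\Big)\,bgy,\qquad |s_i|\le CR .
\]
By Lemma \ref{est}, all intermediate points have $|\pi|\le C\epsilon R$, and the maps $\tau_{s_i}^{\pm1}$ are $\Lambda^C$-Lipschitz along center leaves of $Y$. Each $q_i(t')$ is H\"older jointly in $t'$ and the point, with H\"older constant $\Lambda^C$. This also holds for distances along center leaves of $Y$, because $x=\pi z$ and $q_i(t')$ moves $z$ by the element $\bar q_i(t')$ of $L$. Composing these estimates proves the claim.

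\step{Step 3. A gap in the singular values.}
Fix a constant $K>C_2+10$. Let $\sigma_1\ge\sigma_2\ge\cdots$ be the singular values of $Dg|_{TF}$ at $y_0$, followed by zeros. Since $g$ commutes with $L\cP$, the singular values at any other point differ from these by a factor at most $\Lambda$. Suppose that $\sigma_1>\Lambda^{K^{l+1}}$ for infinitely many $n$. One of the intervals $(\Lambda^{K^i},\Lambda^{K^{i+1}})$, $0\le i\le l$, contains no $\sigma_j$. So along a subsequence there are fixed $j$ and $m\ge1$ with
\[
\sigma_j\ge\Lambda^{Km},\qquad \sigma_{j+1}\le\Lambda^m .
\]
Let $E_n^-$ be the field spanned by the singular directions of $Dg|_{TF}$ of index greater than $j$. Let $E_n^+$ be the image under $Dg$ of its orthogonal complement. Both are fields of subspaces of $\fl$ that depend only on the $X$-coordinate.

We claim that their oscillation on balls of radius $o(1)$ is $o(1)$. For $w\in\cP$, the map $Dg$ expands $Dw\,E_n^-(x_0)$ by at most $\Lambda^{m+1}$. So the angle between this space and $E_n^-(x(wy_0))$ tends to zero, uniformly in $w$. Given $x_n\to x$, write $x_n=x(w_ny_0)$, and pass to a subsequence with $w_n\to w$ in $\cP$. Then $Dw_n\to Dw$ and $x=x(wy_0)$. So the angle between $E_n^-(x_n)$ and $E_n^-(x)$ tends to zero. Compactness of $X$ gives the claim for $E^-_n$. The same argument for $g^{-1}$ gives it for $E_n^+$.

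\step{Step 4. The sets $S$ are too thin.}
Let $S$ be a connected set satisfying \eqref{small}, and let $y\in S$. Take nearly isometric charts of the manifolds $F$ centered at $y$ and at $gy$. Let $P^-$ and $P^+$ be the orthogonal projections onto $E_n^-(y)$ and $E_n^+(gy)$ in these charts. Define
\[
\Psi(p)=(P^-p,\,P^+gp)\quad\text{on}\quad\mathcal U=\{p:|p|<\Lambda^{-1},\ |gp|<\Lambda^{-1}\}.
\]
Split a tangent vector at $p\in\mathcal U$ orthogonally as $\eta=\eta^-+\eta^+$, with $\eta^-\in E_n^-(p)$. Step 3 gives
\begin{align*}
|\eta^-|&\le2|P^-\eta|+2|\eta^+|, & |Dg\,\eta^-|&\le\Lambda^{m+1}|\eta^-|,\\
|Dg\,\eta^+|&\le2|P^+Dg\,\eta|+2|Dg\,\eta^-|, & |\eta^+|&\le\Lambda^{1-Km}|Dg\,\eta^+| .
\end{align*}
It follows that $|\eta|+|Dg\,\eta|\le C\Lambda^{m+1}|D\Psi\,\eta|$. So $\Psi$ is a local diffeomorphism. Radial segments in the ball $B$ of radius $3\Lambda^{-m-3}$ lift to paths that stay in $\mathcal U$. This gives a right inverse $\Theta:B\to\mathcal U$ of $\Psi$ with $\Theta(0)=y$. The set of $p\in S$ with $\Theta\Psi(p)=p$ is open and closed in $S$. Since $S$ is connected, $S\subset\Theta(B)$.

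The graph of $g$ over $\Theta(B)$ is a $C\Lambda^{m+1}$-Lipschitz image of $B$, so it has volume at most $1$. Its volume is also at least $\Lambda^{Km-1}\operatorname{vol}\Theta(B)$. Hence $\operatorname{vol}S\le\Lambda^{1-Km}$. By Step 2, a fixed neighborhood in $F(y_0)$ has volume at most $\Lambda^{C_2m+1-Km}$, which tends to zero. This contradiction completes the proof.
\end{proof}

\section{Relations among the holonomies}\label{sec:rel}

Let $Y_0=\cF k'y_0$, with $k'$ as chosen after \eqref{seq}. By (A2), $LY_0=Y$. Call $\xi\in\fa$ \emph{flat} if every $\xi$-relation acts trivially on $Y_0$. In that case the group generated by the $\xi$-generators acts on $Y_0$ through $N_\xi$, since multiplication in $N_\xi$ is encoded by $\xi$-relations. Flatness depends only on $N_\xi$, so each argument below involves finitely many $\xi$.

\subsection{Relations contracted by the sequence}

\begin{lem}\label{half}
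The vector $v+s\ba$ is flat for every $s\in\R$. If $v$ is central in $\fl$, so is $-v+s\ba$.
\end{lem}

\begin{proof}
Let $y\in Y_0$. By (A2) we can write $y=k'mwy_0$ with $w\in\cP$ and $m\in\Hol(y_0)$. Put $y_n=k_n'mwy_0$, so that $y_n\to y$. With $\beta=\beta(g_n,x_0)$, Lemma \ref{est}(a) gives
\[
\pi(g_ny_n)=p\,\beta m^{-1}(k_n')^{-1}=p\,(\beta m^{-1}\beta^{-1})\,k_ne^{v_n},\qquad |p|\le C\epsilon R .
\]
By Lemma \ref{linear} and $\|v_n-Rv\|\le\epsilon R$, we get
\begin{equation}\label{target}
|\pi(e^{Rv}g_ny_n)|\le C\epsilon R
\end{equation}
for large $n$, with $C$ independent of $y$.

Let $c$ be a $(v+s\ba)$-relation. By Lemma \ref{negl}(3) and \eqref{target}, $c$ moves $g_ny_n$ by at most $e^{-\delta R}$ in its fiber. Proposition \ref{neutral}, applied to $g_n^{-1}$, gives $d(cy_n,y_n)\le\Lambda^Ce^{-\delta R}$. This tends to zero, so $cy=y$.

If $v$ is central in $\fl$, then \eqref{almost} gives $|\beta(g_n^{-1},x)e^{Rv}|\le C\epsilon R$ for all $x$. The same argument then applies to $g_n^{-1}$ and $-v$, with $y_n=y$.
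\end{proof}

\subsection{A flat plane}

When $g_n$ resembles the powers of a unipotent element, $g_n$ and $g_n^{-1}$ contract the same relations. The next lemma finds the missing ones, using words in place of elements of the centralizer.

\begin{lem}\label{plane}
There is a plane $\Pi\subset\fa$ containing $\ba$ such that every vector of $\Pi\setminus\R\ba$ is flat.
\end{lem}

\begin{proof}
If $v$ is central in $\fl$, this is Lemma \ref{half}. Otherwise choose a root $\nu$ of $L$ with $\nu(v)<0$. Choose an $\mathfrak{sl}_2$-triple $(E,v',E')$ with $E\in\fg_\nu$, $E'\in\fg_{-\nu}$ and $v'\in\fa$. Then $v'$ is orthogonal to $\ba$. We show that the vectors $\pm v'+s\ba$ are flat.

Let $\hat x(t)$ be the product of words $q_i$ with $\nu_i(v)<0$ whose value is $e^{tE}$. For large $|s|$, the group $N_{v+s\ba}$ is $(N_v\cap L)U^-$ or $(N_v\cap L)U^+$, according to the sign of $s$. So Lemma \ref{half} shows that
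\begin{equation}\label{exact}
\hat x(t)\,w\,\hat x(t)^{-1}=e^{tE}we^{-tE}\quad\text{on }Y_0,\qquad w\in\cF .
\end{equation}
If $|\eta|\le e^{-R}$, then $Q(\eta E')=e^{\eta E'}c_0$, where $c_0$ is negligible and has trivial value. For moderate $w$, the commutator $[c_0,w]$ is negligible by Lemma \ref{negl}(1). So
\begin{equation}\label{approx}
Q(\eta E')\,w\,Q(\eta E')^{-1}=(\text{a negligible word})\cdot e^{\eta E'}we^{-\eta E'} .
\end{equation}

Put $T=e^{\pm R}$, $\eta=e^{-2R}$ and $t=(T-1)/\eta$. A computation in $\SL_2\R$ shows that the moderate word
\[
W=\hat x(t)\;Q(\eta E')\;\hat x(-t/T)\;Q(-\eta TE')
\]
has value $e^{\pm Rv'}$. Let $c$ be a $(\pm v'+s\ba)$-relation. Apply \eqref{exact} and \eqref{approx} to the four factors of $W$, and use Lemma \ref{negl}(1). We find that on $Y_0$ the word $WcW^{-1}$ equals $e^{\pm Rv'}ce^{\mp Rv'}$ times a word negligible on $Y_0$. By Lemma \ref{negl}(3), $WcW^{-1}$ is negligible on $Y_0$, and hence so is $c$. As $c$ does not depend on $R$, it acts trivially on $Y_0$.
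\end{proof}

\subsection{The holonomies generate $\widetilde G$}\label{sec:group}

\begin{prop}\label{action}
The action of $\cF$ on $Y$ factors through a continuous action of $\widetilde G$.
\end{prop}

\begin{proof}
In this proof values are taken in $\widetilde G$, to which unipotent subgroups lift canonically. Let $\cG$ be the quotient of $\cF$ by the words that have trivial value and act trivially on $Y_0$. Let $\mathcal K$ be the kernel of $\cG\to\widetilde G$. We show that $\mathcal K=1$.

The nonzero restrictions of roots to $\Pi$ span rays $\gamma_1,\dots,\gamma_{2m}$, listed in cyclic order, with $\gamma_{i+m}=-\gamma_i$. Let $U_i$ be the corresponding unipotent subgroups. Put
\[
N_i=U_i\cdots U_{i+m-1},\qquad V_i=U_{i+1}\cdots U_{i+m-1},\qquad Z=Z_{\widetilde G}(\Pi).
\]
Each $U_i$ lies in $U^+$ or $U^-$, or equals $N_\xi\cap L$ for some $\xi\in\Pi$. So it has a lift $\hat U_i\subset\cG$, made of letters or of the words $q_j$. By Lemma \ref{plane}, these lifts generate isomorphic lifts $\hat N_i$ and $\hat V_i$.

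Say that $w\in\cG$ \emph{respects} a lifted subgroup if it normalizes it. It then acts on it as $\bar w$ does. Let $\cD$ be the group of elements with value in $Z$ that respect every $\hat U_i$. Then $\cD\cap\mathcal K$ is central in $\cG$.

\step{Step 1. Opposite rays.}
The Lie algebras of $V_i$ and $V_{i+m}$, together with their brackets, span a nonzero ideal, hence $\fg$. So $\hat U_i$ is generated by its intersections with commutator groups $[\hat U_j,\hat U_k]$, where $\gamma_j,\gamma_k\ne\pm\gamma_i$ and all three groups lie in a common $\hat N_{i'}$. In particular $\cG$ is perfect.

The group $\langle\hat U_i,\hat U_{i+m}\rangle$ respects $\hat V_i$ and $\hat V_{i+m}$. An element of it with value in $Z$ therefore respects each $\hat U_j$ with $\gamma_j\ne\pm\gamma_i$. By the generation just proved, it lies in $\cD$. Consequently an element of $\hat U_i\cD\hat U_{i+m}$ with value in $U_{i+m}ZU_i$ lies in $\hat U_{i+m}\cD\hat U_i$.

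\step{Step 2. The kernel is central.}
Put $\Omega_i=\hat N_i\cD\hat N_{i+m}$. Then
\[
\Omega_i=\hat V_i\,(\hat U_i\cD\hat U_{i+m})\,\hat V_{i+m},\qquad
\Omega_{i+1}=\hat V_i\,(\hat U_{i+m}\cD\hat U_i)\,\hat V_{i+m}.
\]
Let $O$ be the intersection of the open cells $N_iZN_{i+m}$. Use Step 1 and the uniqueness of the decomposition in the open cell defined by $V_i$ and $V_{i+m}$. They show that an element of $\Omega_i$ with value in $O$ lies in $\Omega_{i+1}$, hence in every $\Omega_j$. Also $\hat U_j\Omega_j=\Omega_j$. By induction, a product of elements of the groups $\hat U_j$ whose right partial products have values in $O$ lies in $\Omega_1$. If its value is in $Z$, it lies in $\cD$.

Every element of $\widetilde G$ near $1$ is the value of such a product with all partial products near $1$. Choosing one for each element defines a local homomorphism $\widetilde G\to\cG/(\cD\cap\mathcal K)$. It extends to a homomorphism, since $\widetilde G$ is simply connected. The extension is a section of the value map, and it is onto because its image contains the small letters. So $\mathcal K\subset\cD$, and $\mathcal K$ is central.

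\step{Step 3. The kernel lies in $\cC$.}
By Step 2, every element of $Z^0$ is a value of $\cD$. The group $L$ is generated by the image of $Z^0$ and those $U_i$ that it contains, and the lifts of these $U_i$ respect $U^\pm$. So for each $\ell\in L$ there is a word that conjugates words on $Y_0$ as $\ell$ does. By centrality, a word $c$ with trivial value satisfies $\ell c\ell^{-1}=c$ on $Y_0$. Hence $c(\ell wy)=\ell w(cy)$ for $y\in Y_0$, $w\in\cF$ and $\ell\in L$. As $LY_0=Y$, we get $c\in\cC$. Thus $\mathcal K$ embeds in $\cC$, and its closure $\overline{\mathcal K}$ is a locally compact abelian group.

\step{Step 4. The kernel is trivial.}
Choose a Borel section $s:\widetilde G\to\cF$ with $s(1)=1$, and put $\omega(g,g')=s(g)s(g')s(gg')^{-1}\in\mathcal K$. Let $\chi$ be a continuous character of $\overline{\mathcal K}$. By Bargmann's theorem, every Borel circle-valued $2$-cocycle on a simply connected semisimple Lie group is a coboundary \cite[Chapter VII]{Var}. So $\chi(\omega(g,g'))=b(g)b(g')/b(gg')$ for some function $b$. Then $c\,s(g)\mapsto\chi(c)b(g)$ is a character of $\cG$. It is trivial, since $\cG$ is perfect. So every $\chi$ is trivial on $\mathcal K$, and $\mathcal K=1$.

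Words with trivial value now act trivially on $Y_0$. They form an $L$-invariant set, so they act trivially on $Y=LY_0$. The resulting action is continuous, because the words $u^-Q(\zeta)u^+$ parametrize a neighborhood of $1$ in $\widetilde G$.
\end{proof}

\section{The conjugacy}\label{sec:top}

\begin{prop}\label{conj}
There are a homeomorphism $\psi$ of $X$ close to the identity and a homomorphism $\rho:H\to L$ with the following properties.
\begin{enumerate}
\item $g\psi(z)=\psi(\rho(g)z)$ for $g\in H$. The element $a'=\rho(f)$ is close to $a$, and $\rho(H)$ is unbounded modulo $\langle a'\rangle$.
\item $\psi$ maps $U^-$-orbits into stable leaves and $U^+$-orbits into unstable leaves.
\item $\psi$ preserves $L$-orbits and is uniformly $C^r$ along them.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\hat g$ for the action of $g\in\widetilde G$ on $Y$. Let $\ell$ lie in the connected subgroup of $\widetilde G$ with Lie algebra $\fl$, and put $\kappa_\ell=\ell^{-1}\hat\ell$, where the first factor acts through $L$. These maps preserve fibers, commute with $\widetilde G$, and form a right action. In the model, $\kappa_\ell$ replaces $\pi$ by $\pi\ell$.

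Let $\pi(y)=1$. We claim that $g\mapsto x(\hat gy)$ is injective on a ball of constant radius about $1$. Otherwise $\hat gy'=\ell y'$ for some $y'$ near $y$, some small $g\ne1$ and some small $\ell$. Comparing $z$-coordinates gives $g=\ell$, so $\kappa_\ell y'=y'$. Some power of $\ell$ lies in a fixed compact annulus about $1$, and it also fixes $y'$. This contradicts closeness to the model.

By invariance of domain and degree theory, small pieces of $\widetilde G$-orbits are graphs over balls of constant radius in $X$. Since $L$ permutes the orbits, they are the leaves of a flat connection on the principal $L$-bundle $Y\to X$. Its monodromy $\pi_1(X)\to L$ is close to $1$ on a fixed finite generating set. We have $H^1(\pi_1X,\R)=0$, so the trivial homomorphism is locally rigid \cite{Weil}. Hence the monodromy is trivial.

So the orbit $Y_1$ of $y_0$ is the graph of a continuous function $\pi_*:X\to L$. By (A2), $Y_1=\cP y_0$, so $\pi_*$ is uniformly close to $1$. The map $x\mapsto\pi_*(x)^{-1}x$ is a local homeomorphism close to the identity, hence a homeomorphism. Let $\psi$ be its inverse. Thus $\psi(z(y))=x(y)$ for $y\in Y_1$, and (2) follows from \eqref{char}.

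Each $g\in H$ carries $Y_1$ to another orbit, and every orbit is an $L$-translate of $Y_1$. So $\beta(g,x)=\pi_*(gx)\rho(g)\pi_*(x)^{-1}$ for some $\rho(g)\in L$. This gives (1).

For $y\in Y_1$ we have $\psi(\ell z(y))=x(\kappa_\ell y)$. The maps $\kappa_\ell$ are $C^r$ on fibers, so $\ell\mapsto\kappa_\ell y_0$ is $C^r$ by Theorem \ref{mz}. Finally $\kappa_\ell wy_0=w\kappa_\ell y_0$, and words $w\in\cP$ are uniformly $C^r$ on bounded parts of fibers. This gives (3).
\end{proof}

\section{Smoothness of the conjugacy}\label{sec:smooth}

We return to the original smooth map $f$, and put $h=\phi\circ\psi$. Then $g\circ h=h\circ\rho(g)$ for $g\in H$, and $h$ is uniformly $C^r$ along $L$-orbits. We work with $U=U^-$; the arguments for $U^+$ are symmetric. The spectrum of $Df|_{E^s}$ lies in narrow bands about that of $f_0$, so the following theorem applies.

\begin{thm}[{\cite{GK}, \cite[Theorem 4.6]{Kal}}]\label{nf}
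There are a constant $d_0$ and $C^\infty$ diffeomorphisms $\cH_x:\W^s(x)\to E^s_x$ with $\cH_x(x)=0$, depending continuously on $x$ in the $C^\infty$ topology on bounded sets, such that the following maps are polynomials of degree at most $d_0$:
\[
\cH_{gx}\circ g\circ\cH_x^{-1}\quad(g\in\cZ(f)),\qquad \cH_{x'}\circ\cH_x^{-1}\quad(x'\in\W^s(x)).
\]
\end{thm}

Trivialize $TX$, and define continuous maps
\[
\Psi_x:\fu\to\fg,\qquad \Psi_x(\zeta)=\cH_{hx}\big(h(e^\zeta x)\big).
\]
Write $\fu=\mathfrak v_1\oplus\dots\oplus\mathfrak v_J$ as a sum of irreducible $L$-modules, ordered so that $[\fu,\mathfrak v_j]\subset\bigoplus_{i>j}\mathfrak v_i$.

\begin{lem}\label{direction}
Each $\mathfrak v_j$ contains a vector $\xi_j\ne0$ such that $h$ has continuous derivatives of all orders along the flow of $\xi_j$.
\end{lem}

\begin{proof}
Fix $0\ne\xi\in\mathfrak v_j$. Take a sequence in $\rho(H)$ that diverges modulo $\langle a'\rangle$, and multiply it by suitable powers of $a'$. We get $c_n\in\rho(H)$ with $c_n\to\infty$ and, along a subsequence, $\Ad(c_n)\xi\to\xi_j\ne0$.

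Let $\mathcal E_x\subset C(\R)$ be the space of polynomials of degree at most $d_0$ in the coordinates of $t\mapsto\Psi_x(t\xi)$. Choose $x$ for which $\dim\mathcal E_x$ is maximal. Then the spaces $\mathcal E_{x''}$ vary continuously near $x$. Let $x'\in X$ be arbitrary. The $G$-action on $X$ is mixing, by the Howe--Moore theorem, so there are $x_n\to x$ with $c_nx_n\to x'$. By Theorem \ref{nf}, the coordinates of $t\mapsto\Psi_{c_nx_n}(t\Ad(c_n)\xi)$ lie in $\mathcal E_{x_n}$. In the limit, the coordinates of $t\mapsto\Psi_{x'}(t\xi_j)$ lie in $\mathcal E_x$, for every $x'$.

By Theorem \ref{nf} again, the translates of these coordinate functions are polynomials of degree at most $d_0$ in elements of $\mathcal E_x$. A continuous function on $\R$ whose translates span a finite-dimensional space is smooth. So the coordinate functions lie in a fixed finite-dimensional space of smooth functions. As they depend continuously on $x'$, so do all their derivatives.
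\end{proof}

\begin{lem}\label{fourier}
There is a constant $c>0$, independent of $r$, such that $h$ is uniformly $C^{r'}$ along $U$-orbits for every integer $r'<cr-\dim U$.
\end{lem}

\begin{proof}
Let $\varphi$ be the composition of $h$ with a smooth function, and let $\vartheta\in C_c^\infty(\fu)$. For $x\in X$, $\ell\in L$ near $1$ and $\omega\in\fu^*$, put
\[
I(\ell,\omega)=\int_{\fu}\varphi(\ell e^\zeta x)\,\vartheta(\zeta)\,e^{i\omega(\zeta)}\,d\zeta .
\]
It suffices to prove $I(1,\omega)=O(T^{-cr})$, uniformly in $x$, as $T=|\omega|\to\infty$. Put $\omega_i=\omega|_{\mathfrak v_i}$ and $T_i=T^{2^{-i}}$. Let $j$ be the largest index with $|\omega_j|\ge T_j$. Put $D=\dim G$ and $\varrho=T_j^{-1/(4D)}$.

Since $\mathfrak v_j$ is irreducible, the Taylor polynomial of degree $D$ at $1$ of the function $\ell\mapsto\omega(\Ad(\ell^{-1})\xi_j)$ has norm comparable to $|\omega_j|$. So the $\varrho$-ball about $1$ contains a ball $B$ of comparable radius on which this function has modulus at least a fixed multiple of $\varrho^D|\omega_j|\ge T_j^{3/4}$.

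Let $\ell\in B$, and let $\Xi$ be the right-invariant vector field on $U$ defined by $\Ad(\ell^{-1})\xi_j$. By Lemma \ref{direction}, $\varphi(\ell e^\zeta x)$ has bounded derivatives of all orders along $\Xi$. The derivative of the phase $\omega(\zeta)$ along $\Xi$ is $\omega(\Ad(\ell^{-1})\xi_j)$ plus a polynomial in $\zeta$. That polynomial involves only the $\omega_i$ with $i>j$, so its coefficients are $O(T_j^{1/2})$. Integrating by parts $r$ times along $\Xi$ gives $I(\ell,\omega)=O(T_j^{-3r/4})=O(\varrho^r)$ on $B$.

The function $I(\cdot,\omega)$ is uniformly $C^r$. So on the $\varrho$-ball it is within $O(\varrho^r)$ of a polynomial of degree less than $r$. This polynomial is $O(\varrho^r)$ on $B$, hence on the whole ball. Thus $I(1,\omega)=O(\varrho^r)$, and we may take $c=2^{-J}/(4D)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Choose constants $\mu$ and $C_3$ such that $\|\Ad(a'^k)|_{\fu}\|=O(e^{-\mu k})$ for $k\ge0$ and $f^{-1}$ is $e^{C_3}$-Lipschitz. They depend only on $f_0$. Fix $r$ so large that Lemma \ref{fourier} allows some $r'>C_3/\mu$, and likewise for $U^+$. We have
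\[
\Psi_x=P_k\circ\Psi_{a'^kx}\circ\Ad(a'^k),\qquad P_k=\cH_{hx}\circ f^{-k}\circ\cH_{f^khx}^{-1}.
\]
Replace $\Psi_{a'^kx}$ by its Taylor polynomial of degree $r'-1$ at $0$. On bounded sets this changes the right side by $O(e^{(C_3-\mu r')k})$, which tends to zero. So $\Psi_x$ is a limit of polynomials of degree at most $d_0r'$, and is itself such a polynomial. It depends continuously on $x$. Hence $h$ has continuous derivatives of all orders along $U^-$-orbits, and likewise along $U^+$-orbits.

A function with continuous derivatives of all orders along right-invariant distributions that together generate $\fg$ is smooth \cite[Theorem 2.1]{KS94}. So $h$ is $C^\infty$.

It remains to see that the Jacobian $J_h$ never vanishes. It satisfies $J_h(a'x)=J_f(hx)J_h(x)$, with $e^{-\epsilon}\le J_f\le e^\epsilon$. If $J_h(x)=0$ and $x'\in U^-x$, then $J_h(a'^kx)=0$ for all $k$, and so
\[
|J_h(x')|\le e^{\epsilon k}|J_h(a'^kx')|=O(e^{(\epsilon-\mu)k})\to0 .
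\]
Thus the zero set of $J_h$ is invariant under $U^-$, and likewise under $U^+$. It is therefore $G$-invariant. It is not all of $X$, by Sard's theorem, so it is empty. Hence $h$ is a $C^\infty$ diffeomorphism conjugating the translation by $a'$ to $f$.
\end{proof}

\section{Proof of Theorem \ref{main} and its corollaries}\label{sec:end}

We use \cite[Theorem B]{DWWX}: a smooth diffeomorphism commuting with a weakly mixing affine map is affine.

\begin{proof}[Proof of Theorem \ref{main}]
First let $f_0$ be the translation by $a\in L$. Suppose that $\overline H/\langle f\rangle$ is compact. The group $\langle f\rangle$ is closed and discrete in $\mathrm{Homeo}(X)$, since $f$ has non-trivial stable and unstable bundles. So $\overline H$ maps properly to $\mathrm{Homeo}(X)$, and Lemmas \ref{proper} and \ref{index} give (1).

If the theorem failed, there would therefore be maps $f_j\to f_0$ for which $\overline H/\langle f_j\rangle$ is not compact and the conclusion of Proposition \ref{key} fails. Pass to a subsequence with $v_{f_j}\to v$. By \eqref{orth}, $\|v+s\ba\|\ge1$ for all $s$, so $v$ is orthogonal to $\ba$. Proposition \ref{key} then applies to $f_j$ for large $j$, a contradiction.

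In general, some power $f_0^m$ is the translation by an element of $L$, and we apply the first case to $f^m$. If (1) holds for $f^m$, it holds for $f$, because $\langle f^m\rangle\subset\cZ(f)\subset\cZ(f^m)$. Otherwise $h^{-1}f^mh$ is a mixing translation for some smooth diffeomorphism $h$. Then $h^{-1}fh$ commutes with it, and so is affine.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dim}]
After passing to a power, we may assume that $f_0$ is the translation by $a\in L$. If $f$ is not smoothly conjugate to an affine map, then $\overline H/\langle f\rangle$ is compact, by the preceding proof. Since $f$ is central, $\overline H{}^0=K'\times\R^j$ with $K'$ compact and connected and $j\le1$. The group $K'$ acts freely on a fiber $L$, which is homotopy equivalent to $K_L$. In the mod $2$ spectral sequence of $K'\to L\to L/K'$, the top corner survives. So $L$ has nonzero cohomology in some degree at least $\dim K'$, and $\dim K'\le\dim K_L$. Hence $\dim\cZ(f)\le1+\dim K_L$.

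For sharpness, let $V$ be the vector field of $\ba$. The group $Z_G(\fa)$ has a compact orbit in $X$ \cite{PR}. Its $K_L$-saturation $S$ is a proper compact subset of $X$, invariant under the flow of $V$. Choose a smooth $K_L$-invariant function $\tau$ close to $1$, with $\tau=1$ on $S$ and $\tau>1$ elsewhere. The time-one map $f$ of $\tau V$ commutes with $\R\times K_L$.

Let $\lambda$ be the top Lyapunov exponent of $f_0$. The top exponent of $f$ is $\lambda$ on $S$. For the invariant volume it is $\lambda/\int\tau^{-1}\,d\mathrm{vol}>\lambda$. An affine map has the same exponents at every point, so $f$ is not $C^1$ conjugate to one. By the first part, $\dim\cZ(f)=1+\dim K_L$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sln}]
Here $\dim\cZ(f_0)=\dim L\ge\dim K_L+n-1>\dim K_L+1$. By the proof of Corollary \ref{dim}, $f$ is smoothly conjugate to the translation by some $a'\in L$ close to $a$. Then $\dim Z_G(a')=\dim\cZ(f)\ge\dim L$. The Lie algebra of $Z_G(a')$ lies in $\fl$, because $\Ad a'$ is hyperbolic on $\fu^+\oplus\fu^-$. So $a'$ centralizes $\fl$, which contains all traceless diagonal matrices. Hence $a'$ is diagonal, and it is positive because it is close to $a$.
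\end{proof}

\begin{thebibliography}{99}

\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's Property (T)}, Cambridge Univ. Press, 2008.

\bibitem{DK} D. Damjanovi\'c and A. Katok, Local rigidity of partially hyperbolic actions II, \emph{Int. Math. Res. Not.} (2011).

\bibitem{DWWX} D. Damjanovi\'c, A. Wilkinson, C. Wu and D. Xu, The symmetries of affine $K$-systems and a program for centralizer rigidity, arXiv:2504.09084.

\bibitem{DWX} D. Damjanovi\'c, A. Wilkinson and D. Xu, Pathology and asymmetry: centralizer rigidity for partially hyperbolic diffeomorphisms, \emph{Duke Math. J.} 170 (2021).

\bibitem{GK} M. Guysinsky and A. Katok, Normal forms and invariant geometric structures for dynamical systems with invariant contracting foliations, \emph{Math. Res. Lett.} 5 (1998).

\bibitem{HPS} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant Manifolds}, Lecture Notes in Math. 583, Springer, 1977.

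\bibitem{Kal} B. Kalinin, Non-stationary normal forms for contracting extensions, arXiv:2006.12662.

\bibitem{KK} A. Katok and A. Kononenko, Cocycles' stability for partially hyperbolic systems, \emph{Math. Res. Lett.} 3 (1996).

\bibitem{KS94} A. Katok and R. Spatzier, Subelliptic estimates of polynomial differential operators and applications to rigidity of abelian actions, \emph{Math. Res. Lett.} 1 (1994).

\bibitem{KS97} A. Katok and R. Spatzier, Differential rigidity of Anosov actions of higher rank abelian groups and algebraic lattice actions, \emph{Proc. Steklov Inst. Math.} 216 (1997).

\bibitem{MZ} D. Montgomery and L. Zippin, \emph{Topological Transformation Groups}, Interscience, 1955.

\bibitem{PR} G. Prasad and M. S. Raghunathan, Cartan subgroups and lattices in semi-simple groups, \emph{Ann. of Math.} 96 (1972).

\bibitem{PSW} C. Pugh, M. Shub and A. Wilkinson, H\"older foliations, \emph{Duke Math. J.} 86 (1997).

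\bibitem{PSW12} C. Pugh, M. Shub and A. Wilkinson, H\"older foliations, revisited, \emph{J. Mod. Dyn.} 6 (2012).

\bibitem{RSS} D. Repov\v s, A. Skopenkov and E. \v S\v cepin, $C^1$-homogeneous compacta in $\R^n$ are $C^1$-submanifolds of $\R^n$, \emph{Proc. Amer. Math. Soc.} 124 (1996).

\bibitem{RHW} F. Rodriguez Hertz and Z. Wang, Global rigidity of higher rank abelian Anosov algebraic actions, \emph{Invent. Math.} 198 (2014).

\bibitem{Sag} R. Saghin, On invariant holonomies between centers, \emph{Ergodic Theory Dynam. Systems} 45 (2025).

\bibitem{Smale} S. Smale, Mathematical problems for the next century, \emph{Math. Intelligencer} 20 (1998).

\bibitem{Var} V. S. Varadarajan, \emph{Geometry of Quantum Theory}, 2nd ed., Springer, 1985.

\bibitem{Vin} K. Vinhage, On the rigidity of Weyl chamber flows and Schur multipliers as topological groups, \emph{J. Mod. Dyn.} 9 (2015).

\bibitem{VW} K. Vinhage and Z. J. Wang, Local rigidity of higher rank homogeneous abelian actions: a complete solution via the geometric method, \emph{Geom. Dedicata} 200 (2019).

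\bibitem{Wang} Z. W. Wang, Local centralizer rigidity near elements of the Weyl chamber flow, arXiv:2309.07282.

\bibitem{Wang26} Z. W. Wang, Local centralizer rigidity for twisted Weyl chamber flows, arXiv:2606.09075.

\bibitem{WW} Z. W. Wang and A. Wilkinson, Local centralizer rigidity for a non-generic diagonal map, arXiv:2609.04643.

\bibitem{Weil} A. Weil, Remarks on the cohomology of groups, \emph{Ann. of Math.} 80 (1964).

\bibitem{Wil} A. Wilkinson, The cohomological equation for partially hyperbolic diffeomorphisms, \emph{Ast\'erisque} 358 (2013).

\bibitem{Zeg} A. Zeghib, Isometry groups and geodesic foliations of Lorentz manifolds, Part I, \emph{Geom. Funct. Anal.} 9 (1999).

\end{thebibliography}

\end{document}
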